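\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[hidelinks,bookmarksnumbered=true]{hyperref}

\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
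\title{Sharp $L^2\to L^r$ extension estimates over finite fields\\in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Mockenhaupt and Tao showed that a uniform $L^r$ extension estimate for an $m$-dimensional variety in $\F_q^d$ requires $r\ge2d/m$. For all $1\le m<d$ and every finite field, we give an explicit variety that satisfies the $L^2\to L^r$ estimate for every $r>2d/m$. The weak-type endpoint also holds when $m$ and $d$ are coprime. These results follow from a general theorem, valid in any codimension and for all real exponents, which deduces extension estimates from the dimensions of the rational linear sections of the cone at infinity. The key ingredient is a Plancherel inequality for varieties of arbitrary degree, which we derive from the hard Lefschetz theorem. As an application, we obtain explicit sets of $q^{d-1}$ frequencies whose loss still permits the recovery of every signal with at most $\varepsilon_dq^d$ nonzero entries.
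\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The finite field restriction problem of Mockenhaupt and Tao~\cite{MT} concerns exponential sums with arbitrary coefficients whose frequencies lie on an algebraic variety. An even moment of such a sum can be bounded by counting solutions of equations, and most of the known sharp estimates rest on this. However, the best exponent that the dimension of a variety allows is rarely an even integer. This paper develops a method that applies to all real exponents.

Let $q$ be a prime power, and let $\chi$ be a nontrivial additive character of $\F_q$. A variety $S\subset\A^d$ has \emph{complexity at most $\delta$} if it is the zero set, over $\Fb$, of polynomials of degree at most $\delta$ with coefficients in $\F_q$. Its \emph{asymptotic cone} $S_\infty\subseteq\Fb^d$ consists of the origin and the lines representing the points at infinity of $S$. We have $\dim S_\infty=\dim S$. A linear subspace of $\Fb^d$ is \emph{rational} if it is defined over $\F_q$.

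We equip $\F_q^d$ with counting measure $dc$ and $S(\F_q)$ with the uniform probability measure $d\sigma$. For $f:S(\F_q)\to\mathbb C$, put
\[
 (f\,d\sigma)^\vee(x)=\frac1{|S(\F_q)|}\sum_{\xi\in S(\F_q)}f(\xi)\chi(x\cdot\xi).
\]
Let $R_S^*(p\to r)$ be the norm of this operator from $L^p(S,d\sigma)$ to $L^r(\F_q^d,dc)$. One asks when this norm is bounded uniformly in $q$.

For $E,\Sigma\subseteq\F_q^d$, let $\K(E,\Sigma)$ be the best constant in
\[
 \sum_{x\in E}\Bigl|\sum_{\xi\in\Sigma}f(\xi)\chi(x\cdot\xi)\Bigr|^2
 \le\K(E,\Sigma)\sum_{\xi\in\Sigma}|f(\xi)|^2 .
\]
It is subadditive in each of $E$ and $\Sigma$. The constants implicit in $\lesssim$ and $\approx$ never depend on the field or its characteristic.

\subsection{Earlier work}

Suppose that $|S(\F_q)|\approx q^m$. Mockenhaupt and Tao~\cite[Section~4]{MT} proved that $R_S^*(p\to r)\lesssim1$ requires
\begin{equation}\label{eq:necessary}
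 r\ge\frac{2d}{m}\qquad\text{and}\qquad r\ge\frac{p'd}{m},
\end{equation}
where $p'$ is the conjugate exponent. They showed that these conditions suffice for the moment curve in characteristic greater than $d$, where $2d/m$ is even. For the anisotropic paraboloid in $\F_q^3$ they conjectured the $L^2\to L^3$ estimate. Their Stein--Tomas argument gives at best
\begin{equation}\label{eq:stein-tomas}
 r\ge2+\frac{4(d-m)}{m}
\end{equation}
for $p=2$. Fraser and Rakhmonov~\cite{FR} refined that argument by using averages of the Fourier transform of $d\sigma$.

Most later work concerns quadrics. Iosevich and Koh~\cite{IK} proved~\eqref{eq:stein-tomas} for spheres. The exponent $2+4/d$ was reached by Iosevich, Koh and Lewko~\cite{IKL} for paraboloids in high even dimensions, and by Pham and Xue~\cite{PXeven} for spheres in all even dimensions. Lewko~\cite{Lewko} obtained $r>10/3$ for the anisotropic paraboloid in dimension three over prime fields. Pham and Xue~\cite{PXodd} determined the sharp $L^p\to L^4$ range for spheres in odd dimensions and applied it to signal recovery. That paper is our starting point. These improvements on Stein--Tomas all pass through a fourth moment, and none reaches the exponent $2d/m=2+2/(d-1)$ when $d\ge3$.

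The estimate $R_S^*(2\to r)\lesssim1$ at $r=2d/m$ says that $S(\F_q)$ is a $\Lambda(r)$ set of the largest possible size. Rudin~\cite{Rudin} constructed such sets for even $r$. For other $r>2$ their existence is a theorem of Bourgain~\cite{Bourgain}, proved by random selection; see also~\cite{BIK}. To our knowledge, no variety was known to attain or approach the exponent $2d/m$ unless this number is an even integer.

\subsection{The problem and the main results}

The preceding discussion leads to the following question.

\begin{problem}\label{prob:main}
Given $1\le m<d$, is there an $m$-dimensional variety in $\A^d$, of bounded complexity, whose extension range is described by~\eqref{eq:necessary}?
\end{problem}

We show that there is one, up to the boundary of the range. Euclidean spheres arise by inverting affine subspaces, and we use the same construction in a field. Write $\F_{q^d}=\F_q(\theta)$ and identify this field linearly with $\F_q^d$. Let $S_{m,d}$ be the Zariski closure of the image of the rational map
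\[
 \A^m\dashrightarrow\A^d,\qquad
 (t_0,\ldots,t_{m-1})\longmapsto\frac1{\theta^m+t_{m-1}\theta^{m-1}+\cdots+t_0}.
\]
It has dimension $m$ and complexity $O_d(1)$, and $|S_{m,d}(\F_q)|\approx_dq^m$. The curve $S_{1,2}$ is a circle.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, let $1\le m<d$, and put $S=S_{m,d}$. Then
\[
 R_S^*(2\to r)\lesssim_{d,r}1\qquad\text{for every }r>\frac{2d}{m}.
\]
More generally, $R_S^*(p\to r)$ is bounded if both inequalities in~\eqref{eq:necessary} are strict, and unbounded if one of them fails. If $\gcd(m,d)=1$, then also
\[
 \norm{(f\,d\sigma)^\vee}_{L^{2d/m,\infty}(\F_q^d,dc)}\lesssim_d\norm f_{L^2(S,d\sigma)}.
\]
\end{theorem}

The exponent $2d/m$ is half as far from $2$ as the exponent in~\eqref{eq:stein-tomas}. For $(m,d)=(3,5)$, $(5,7)$ and $(7,10)$ it equals $10/3$, $14/5$ and $20/7$. Every rational number greater than $2$ occurs as a weak-type endpoint.

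Theorem~\ref{thm:main} is a case of the following criterion. It assumes no smoothness, curvature or Fourier decay.

\begin{theorem}\label{thm:general}
Let $S\subset\A^d$ have dimension $m$, where $1\le m<d$, and complexity at most $\delta$. Let $2<r<\infty$, and suppose that
\begin{equation}\label{eq:sections}
 m-\dim(S_\infty\cap U)\ge\frac2r\,(d-\dim U)
\end{equation}
for every rational linear subspace $U$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If~\eqref{eq:sections} is strict for $0<\dim U<d$, then
\begin{equation}\label{eq:local}
 \K(E,S(\F_q))\lesssim_{d,\delta,r}q^m|E|^{1-2/r}\qquad(E\subseteq\F_q^d).
\end{equation}
\item If $|S(\F_q)|\gtrsim q^m$, then $R_S^*(2\to s)\lesssim1$ for every $s>r$. If the strict inequalities in \textup{(i)} hold as well, then the extension operator is of weak type $(2,r)$, uniformly in $q$.
\end{enumerate}
\end{theorem}

The case $U=0$ of~\eqref{eq:sections} is the condition $r\ge2d/m$. It is essential that only rational subspaces occur. Indeed, $S_\infty$ always contains lines over $\Fb$, and each of them violates~\eqref{eq:sections} at $r=2d/m$.

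The main step is a Plancherel inequality for curved varieties. Let $\dim S=k$. We say that $F_1,\ldots,F_{d-k}\in\Fb[x]$ are \emph{transverse to $S$ along $E$} if they vanish on $E$ and, at each point of $E$, their gradients are independent and span a subspace that meets $S_\infty$ only at the origin.

\begin{theorem}\label{thm:plancherel}
Let $S\subset\A^d$ be an irreducible variety over $\Fb$ of dimension $k$, where $1\le k<d$, and suppose that $S$ is nonsingular at every point of $\Sigma=S\cap\F_q^d$. If $F_1,\ldots,F_{d-k}$ are transverse to $S$ along $E\subseteq\F_q^d$, then
\[
 \K(E,\Sigma)\le q^k\deg S\prod_{i=1}^{d-k}\deg F_i .
\]
\end{theorem}

Equality holds for rational linear spaces. When $S$ is the torus $\xi_1\cdots\xi_d=1$ and $E=\Sigma$, the theorem recovers Deligne's bound $dq^{(d-1)/2}$ for the corresponding hyper-Kloosterman sums. For our purposes the point is that the degrees may be large, and that nothing is assumed about the zero set of the $F_i$ away from $E$. The polynomial method then supplies suitable $F_i$ for a large part of any set $E$.

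The proof of Theorem~\ref{thm:plancherel} follows the pattern of Weil's proof of the Riemann hypothesis for curves. We realize the Fourier matrix by intersection numbers on a variety of Deligne--Lusztig type and apply an inequality of Hodge index type. The cycles have high codimension, so the Hodge index theorem does not apply. We prove a substitute in Proposition~\ref{prop:positivity}. The use of hard Lefschetz to control signs is inspired by Ito~\cite{Ito} and de Cataldo and Migliorini~\cite{dCM}.

Two limitations should be noted. We do not prove the strong-type estimate at $r=2d/m$; the weak-type bound gives it with a factor $(\log q)^{1/r}$. Also, Theorem~\ref{thm:general} does not settle the conjectures for quadratic spheres and paraboloids, whose asymptotic cones contain large rational subspaces.

In Section~\ref{sec:recovery} we apply Theorem~\ref{thm:main} to $\Lambda(s)$ sets and sparse recovery.

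\section{Preliminaries}\label{sec:preliminaries}

\subsection{Consequences of the hard Lefschetz theorem}

Projective varieties are irreducible and defined over $\Fb$. Cohomology has coefficients in $\overline\Q_\ell$, where $\ell\nmid q$. We trivialize Tate twists and omit pullback symbols. Divisors have rational coefficients. Let $A^i(X)\subseteq H^{2i}(X)$ be the $\Q$-span of the classes $\operatorname{ch}_i$ of vector bundles. These spaces form a ring, which contains the classes of regularly embedded subschemes. For Gysin maps and the excess intersection formula on singular schemes, see~\cite{Riou}.

The intersection cohomology $IH^*(X)$ is a module over $H^*(X)$ and receives a map from it. It has a perfect pairing $\langle\ ,\ \rangle$ and satisfies the K\"unneth formula and the hard Lefschetz theorem. We use the decomposition theorem~\cite[5.3.8, 5.4.5, 5.4.10]{BBD}: under a morphism of projective varieties, the direct image of the intersection complex is a sum of shifted simple perverse sheaves, and the cohomology of each summand satisfies hard Lefschetz. It has the following standard consequences.
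\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Let $X'\to X$ be an alteration with $X'$ smooth and projective; one exists by~\cite{deJong}. Then $IH^*(X)$ is a direct summand of the $H^*(X)$-module $H^*(X')$, compatibly with the class $1$. We always divide integrals over $X'$ by the degree of the alteration.
\item\label{D2} Let $X\to T$ be a surjection onto a smooth projective variety, with general fiber $V$ of class $\tau$. The restrictions to $V$ of classes in $IH^*(X)$ are exactly the monodromy-invariant classes. A class $\alpha$ restricts to zero if and only if $\tau\alpha=0$.
\item\label{D3} Let $Y\to Y_0$ be a morphism of projective varieties with $Y$ smooth. The rank of $L:H^i(Y)\to H^{i+2}(Y)$ is the same for all ample divisors $L$ on $Y_0$.
\end{enumerate}

\begin{lemma}\label{lem:lefschetz}
Let $Y$ be smooth and projective of dimension $2n+s$, where $s\ge1$. Let $L_1,\ldots,L_s$ be semiample, and let $M$ be a divisor such that $L_1\pm\varepsilon M$ are semiample for some $\varepsilon>0$. If $\alpha\in H^{2n}(Y)$ and $L_1\cdots L_s\alpha=0$, then $\int_Y\alpha^2ML_2\cdots L_s=0$.
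\end{lemma}
\begin{proof}
Let $s=1$. For rational $|t|<\varepsilon$, the divisors $L_1+tM$ are pulled back from ample divisors on a single variety. By~\ref{D3}, the symmetric forms $(\alpha,\alpha')\mapsto\int\alpha\alpha'(L_1+tM)$ have constant rank. Their derivative at $t=0$ therefore vanishes on the kernel of the form at $t=0$, as required.

Let $s>1$. We may assume that $L_s$ is base point free and nontrivial. Put $\beta=L_1\cdots L_{s-1}\alpha$. The universal member of $|L_s|$ is a projective bundle over $Y$, so its cohomology is generated by classes from $Y$ and from $|L_s|$. Since $L_s\beta=0$, Poincar\'e duality shows that $\beta$ is killed there by the class of a fiber over $|L_s|$. By~\ref{D2}, $\beta$ vanishes on a general member of $|L_s|$. Apply the induction hypothesis to smooth alterations of the components of that member, and sum with multiplicities.
\end{proof}

\begin{lemma}\label{lem:blowup}
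Let $X$ be projective of dimension $2n+1$, where $n\ge1$. Let $C\subset X$ be an irreducible, regularly embedded subscheme of dimension $n$ with normal bundle $\mathcal N$. Assume that $X$ is smooth, or that a neighborhood of $C$ has a smooth retraction onto $C$. Let $\widetilde X$ be the blow-up along $C$, with exceptional divisor $\E$. For a divisor $L$ on $X$ and a rational $w>0$, set
\[
 \widetilde L=L-w\E,\qquad
 \lambda=\int_C\sum_{i=0}^nc_i(\mathcal N^\vee)(L/w)^{n-i}.
\]
There are classes $y\in H^{2n}(\widetilde X)$ and $\phi\in H^{2n+2}(\widetilde X)$, supported on $\E$, such that
\[
 \widetilde Ly=[C]-(-1)^n\lambda\phi,\qquad
 \widetilde L\alpha=L\alpha-w\langle\alpha,[C]\rangle\phi
 \quad\text{for all }\alpha\in IH^{2n}(X).
\]
\end{lemma}
\begin{proof}
In the first case we work in ordinary cohomology. In the second, the intersection complex of $X$ pulls back to those of $C$ and $\widetilde X$, up to shift. In both cases $\alpha|_C=\langle\alpha,[C]\rangle\,\mathrm{pt}$, where $\mathrm{pt}\in H^{2n}(C)$ has degree one. Let $j$ be the inclusion of $\E$ and put $\phi=j_*\mathrm{pt}$. This gives the second identity.

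With $\zeta=-\E|_\E$, the excess intersection formula reads $[C]=j_*\sum_ic_i(\mathcal N)\zeta^{n-i}$. Divide this polynomial in $\zeta$ by $L+w\zeta$. The remainder is $(-1)^n\lambda\,\mathrm{pt}$. Let $y$ be the image of the quotient under $j_*$.
\end{proof}

\subsection{A positivity theorem}

Let $V$ be projective with an ample divisor $h$, and let $\gamma\in A^a(V)$. In the Lefschetz decomposition of $\gamma$ in $IH^*(V)$, let $\gamma_l$ be the primitive class of degree $\dim V-l$. Define
\[
 \nu_l(\gamma,\gamma')=(-1)^{(\dim V-l)/2}\langle\gamma_l,h^l\gamma'_l\rangle,
 \qquad\nu_l(\gamma)=\nu_l(\gamma,\gamma).
\]
The classes $\gamma_l$ are not known to be algebraic, so these numbers lie a priori only in $\overline\Q_\ell$.

\begin{proposition}\label{prop:positivity}
There are a $\Q$-subalgebra $R\subset\overline\Q_\ell$ and a ring homomorphism $\rho:R\to\mathbb R$ such that, for all $V,h,\gamma,l$ as above,
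\[
 \nu_l(\gamma)\in R\qquad\text{and}\qquad\rho(\nu_l(\gamma))\ge0.
\]
\end{proposition}

\begin{proof}
We construct a set of elements of $\overline\Q_\ell$ that behave like positive numbers. We then show that the $\nu_l(\gamma)$ are bounded with respect to this set, and finally that they cannot be negative.

\emph{Step 1: slopes.} Call $\kappa\in\overline\Q_\ell$ a \emph{slope} if there are a smooth projective variety $X$ of some dimension $2n+1$, divisors $\tau$ and $L$, and a class $\alpha\in H^{2n}(X)$, such that $\tau$ and $L-\varepsilon\tau$ are semiample for some $\varepsilon>0$, and
\[
 \tau^2=0,\qquad L\alpha=\kappa\tau\alpha,\qquad\int_X\tau\alpha^2\ne0.
\]
Positive rationals are slopes, with $X=\PP^1$. Slopes are nonzero by Lemma~\ref{lem:lefschetz}. We claim that
\begin{equation}\label{eq:semiring}
 \sum_{i=1}^u\prod_{j=1}^v\kappa_{ij}\ne0
\end{equation}
for all slopes $\kappa_{ij}$. Take corresponding data $X_{ij},\tau_{ij},L_{ij},\alpha_{ij}$. On $\PP^1\times\prod X_{ij}$, let $\sigma$ be the point class of $\PP^1$, put $\alpha=\prod\alpha_{ij}$, and consider the $uv+1$ semiample divisors
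\[
 \sum_iL_{i1},\qquad\tau_{ij}+L_{i,j+1}\quad(j<v),\qquad\tau_{iv}+\sigma.
\]
Expand their product with $\alpha$. A term vanishes if it contains two divisors from the same factor, so each surviving term uses every factor once. If the first divisor contributes $L_{i1}$, then the term must contain $L_{i1},\ldots,L_{iv},\sigma$ and all $\tau_{i'j}$ with $i'\ne i$. The product is therefore the left side of~\eqref{eq:semiring} times $\sigma\prod\tau_{ij}\alpha_{ij}$. If it vanished, Lemma~\ref{lem:lefschetz} with $M=L_{11}$ would give $\prod_j\kappa_{1j}=0$. This proves~\eqref{eq:semiring}.

Let $\Pi$ be the set of quotients of sums of the form~\eqref{eq:semiring}. It contains $\Q_{>0}$, is closed under sums, products and quotients, and does not contain $0$.

\emph{Step 2: a construction of slopes.} Let $\dim V=2n\ge2$ and $\gamma\in A^n(V)$, and let $Y\to V$ be a smooth alteration. Write $(\alpha,\alpha')=(-1)^n\int_Y\alpha\alpha'$. By~\ref{D1}, we can write $\gamma=x+hx'$ in $H^*(Y)$ with $hx=0$. For any such decomposition, $(x,x)=\nu_0(\gamma)$.

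We represent $\gamma$ by a single cycle, following Kleiman~\cite{Kleiman}. The Adams operations show that a nonzero multiple of $\gamma$ is the total Chern character of an element of $K^0(V)$. That element is the difference of a vector bundle $\mathcal V$ and a sum of powers of the polarization. After a large twist, the sections of $\mathcal V$ take arbitrary values at any two points, and $c_n(\mathcal V)=a\gamma+bh^n$ with $a,b\in\Q$ and $a\ne0$. We may assume that $\operatorname{rank}\mathcal V\ge n$.

Let $C\subset Y$ be the locus where $\operatorname{rank}\mathcal V-n+1$ general sections of $\mathcal V$ over $V$ are dependent. The next degeneracy locus has expected codimension $2n+2$, so it is empty. Thus $C$ is regularly embedded of dimension $n$, and $[C]=ax+hx''$ for some $x''$. Every component of $C$ meets the open set where $Y\to V$ is finite. Moreover, the pairs of points of $C$ with distinct images in $V$ form an irreducible family as the sections vary. Hence $C$ is irreducible.

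Let $\tau$ be the fiber class of $Y\times\PP^1\to\PP^1$. Apply Lemma~\ref{lem:blowup} to a copy of $C$ in one fiber, with $L=h+s\tau$. Fix $w$ small. Then $\lambda>0$, and $\widetilde L$ is semiample for all large $s$, since it is pulled back from an ample divisor on a blow-up of $V\times\PP^1$. For $\alpha\in H^{2n}(Y)$ with $h\alpha=0$, put
\[
 \widetilde\alpha=\alpha-\frac{wa}{\lambda}(\alpha,x)(y-\tau x'').
\]
The lemma gives
\begin{equation}\label{eq:rank-one}
 \tau\widetilde\alpha=\tau\alpha,\qquad
 \widetilde L\widetilde\alpha=\tau\bigl(s\alpha-c\,(\alpha,x)x\bigr),
 \qquad c=wa^2/\lambda\in\Q_{>0}.
\end{equation}
The correction $\widetilde\alpha-\alpha$ is supported in the chosen fiber. We may therefore perform several such blow-ups in different fibers, and their contributions to~\eqref{eq:rank-one} add. After passing to a smooth alteration, we see that every eigenvalue of the resulting operator with a nonisotropic eigenvector is a slope, provided that $s$ is large.

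\emph{Step 3: boundedness.} Taking $\alpha=x$ in~\eqref{eq:rank-one} shows that $s-\nu_0(\gamma)\in\Pi$ for all large rational $s$. This also holds, trivially, if $\nu_0(\gamma)=0$ or $V$ is a point.

If $\gamma\times\gamma'$ has the middle degree on $(V\times V',h+h')$, then
\begin{equation}\label{eq:clebsch}
 \nu_0(\gamma\times\gamma')=\sum_l\frac{\nu_l(\gamma)\nu_l(\gamma')}{l+1}.
\end{equation}
Indeed, only Lefschetz strings of equal length contribute, and the primitive part of $h^i\gamma_l\times h'^{\,l-i}\gamma_l'$ is $(l+1)^{-1}\sum_j(-1)^{i+j}h^j\gamma_l\times h'^{\,l-j}\gamma'_l$. If $\gamma'$ is the appropriate power of the hyperplane class on $\PP^l$, then $\nu_l(\gamma)=(l+1)\nu_0(\gamma\times\gamma')$. It therefore suffices to prove the proposition for $l=0$ and $\gamma$ of the middle degree.

Fix such a $\gamma$, and choose $s$ so large that $m_l=s-\nu_l(\gamma)\in\Pi$ for all even $l\le\dim V$. Write $a\preceq b$ if $b-a\in\Pi\cup\{0\}$, and put $M=\sum m_l$. Applying the upper bound to $\gamma\times\gamma$ and using~\eqref{eq:clebsch}, we get $\sum m_l^2\preceq C_1(1+M)$ for some integer $C_1$. For $a,b\in\Pi$ we have $ab\preceq a^2+b^2$, because $a^2-ab+b^2=(a^3+b^3)/(a+b)$; compare~\cite{Fritz}. Hence $M^2\preceq C_2(1+M)$ for some integer $C_2$, and
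\[
 C_2+1-M=\frac{1+C_2(1+M)-M^2}{1+M}\in\Pi.
\]
It follows that $\nu_0(\gamma)$ belongs to
\[
 R=\{a\in\overline\Q_\ell:\ s\pm a\in\Pi\text{ for some integer }s\}.
\]
This set is a $\Q$-algebra, by the identity $(s+a)(t+b)+(s-a)(t-b)=2(st+ab)$. Its subset $R_+=(R\cap\Pi)\cup\{0\}$ contains $\Q_{\ge0}$, is closed under sums and products, omits $-1$, and satisfies $R=R_++\mathbb Z$. By the Kadison--Dubois theorem~\cite[Theorem~5.4.4]{Marshall}, these properties imply that there is a ring homomorphism $\rho:R\to\mathbb R$ that is nonnegative on $R_+$.

\emph{Step 4: positivity.} Keep the notation of Step~2, put $\nu=(x,x)$, and suppose that $\rho(\nu)<0$. Let $Y_1=Y\times(\PP^1)^{2n}$, with divisor $h+\sigma$, where $\sigma=\sigma_1+\cdots+\sigma_{2n}$ is the sum of the point classes. Put
\[
 e=\sum_{i=0}^{2n}(-1)^ih^i\sigma^{2n-i},\qquad
 e'=\prod_{i=1}^n(\sigma_{2i-1}-\sigma_{2i}).
\]
The classes $e$ and $xe'$ are orthogonal and are killed by $h+\sigma$. Also, $(e,e)\in\Q_{>0}$ and $(xe',xe')=2^n\nu$. Choose a small rational $t\ne0$ such that $v=e+txe'$ satisfies $\rho((v,v))>0$.

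On $Y_1\times Y\times\PP^1$ we perform blow-ups of two kinds. The first is the product with $Y$ of the construction of Step~2 for the class $e+t\gamma e'$ on $Y_1$. The second is that construction for the class $e\times\gamma$ on $Y_1\times Y$. On the classes $\alpha\times x$ with $\alpha\in\operatorname{span}(e,xe')$, the operator in~\eqref{eq:rank-one} becomes $s-\Phi$, where
\[
 \Phi\alpha=c_1(\alpha,v)v+c_2\nu(\alpha,e)e,\qquad c_1,c_2\in\Q_{>0}.
\]
By repeating the blow-ups, we can make $c_1/c_2$ any positive rational. Now
\[
 \operatorname{tr}\Phi=c_1(v,v)+c_2\nu(e,e),\qquad
 \det\Phi=2^nc_1c_2t^2(e,e)\nu^2 .
\]
The two terms of the trace have opposite signs under $\rho$. We can therefore arrange that $\rho((\operatorname{tr}\Phi)^2-4\det\Phi)<0$. Then $\Phi$ is a self-adjoint operator with distinct eigenvalues on a nondegenerate plane, so its eigenvectors are nonisotropic. For large $s$, the eigenvalues $\kappa_\pm$ of $s-\Phi$ are slopes. Consequently $\kappa_+^j+\kappa_-^j\in R_+$ for every $j\ge1$. But $\rho(\kappa_+^j+\kappa_-^j)=2\operatorname{Re}z^j$ for a nonreal complex number $z$, and this is negative for some $j$. This contradiction completes the proof.
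\end{proof}

\begin{remark}
If $V$ is smooth and $\gamma$ is itself primitive, the numbers involved are rational. The proposition then gives the semidefinite form of the inequality in the Hodge standard conjecture. We make no claim of definiteness. For the conjecture on abelian varieties, see~\cite{Ancona,OpenAI}. Our application needs singular varieties and nonprimitive classes.
\end{remark}

From now on we localize $R$ at $\ker\rho$, so that $a\in R$ is invertible whenever $\rho(a)\ne0$. Let $X$ be projective of dimension $2n+1$, with $L$ ample. For $\omega,\omega'$ in the $R$-span of $A^{n+1}(X)$, define
\[
 G_L(\omega,\omega')=(-1)^n\langle L^{-1}\omega,\omega'\rangle
 =\sum_j(-1)^j\nu_{2j+1}(\omega,\omega')\in R,
\]
where $L^{-1}:IH^{2n+2}(X)\to IH^{2n}(X)$. In this formula, $L^{-1}\omega$ may be replaced by any solution of $Ly=\omega$ on a smooth alteration. If $L\omega=0$, only the term $j=0$ remains. Proposition~\ref{prop:positivity} and Cauchy--Schwarz then give
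\begin{equation}\label{eq:CS}
 \rho G_L(\omega,\omega)\ge0,\qquad
 \bigl(\rho G_L(\omega,\omega')\bigr)^2\le\rho G_L(\omega,\omega)\cdot\rho\nu_1(\omega')
 \qquad(L\omega=0).
\end{equation}

\subsection{Polynomials with independent gradients}

The next lemma is in the spirit of Chardin and Philippon~\cite{CP} and Walsh~\cite{Walsh}. Its multiplicity argument is that of Faltings's product theorem~\cite{Faltings}.

\begin{lemma}\label{lem:polynomials}
Let $0<\varepsilon<1$ and $\varnothing\ne E\subseteq\F_q^d$. There are a subset $E'\subseteq E$, real numbers $1\le D_1\le\cdots\le D_d$, and polynomials $F_1,\ldots,F_d\in\F_q[x]$ that vanish on $E'$ and have independent gradients at each of its points, such that
\[
 \deg F_i\lesssim_{d,\varepsilon}D_i,\qquad D_1\cdots D_d\le|E|,\qquad
 |E'|\gtrsim_{d,\varepsilon}(D_1/D_d)^\varepsilon|E|.
\]
\end{lemma}
\begin{proof}
Let $H_Y(D)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $D$. For a nonempty finite set $Y$ and $0\le j\le d$, put
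\[
 \mu_j(Y)=\max_{D\ge1}H_Y(D)D^{-j}.
\]
This sequence is nonincreasing and log-convex in $j$. Also, $\mu_0(Y)=|Y|$ and $1\le\mu_j(Y)\lesssim|Y|^{1-j/d}$.

Let $\eta=\varepsilon/(2d^2)$, and choose a nonempty $E_0\subseteq E$ that maximizes $|E_0|\prod_{j=1}^d\mu_j(E_0)^{-\eta}$. Write $\mu_j=\mu_j(E_0)$ and $D_i=\mu_{d-i}/\mu_{d-i+1}$. Then $1\le D_1\le\cdots\le D_d$ and $\prod D_i=|E_0|/\mu_d\le|E|$. With $\vartheta=|E_0|/|E|$, we have $\mu_j\ge D_1^{d-j}$ and $\mu_j(E)\lesssim D_d^{d-j}/\vartheta$. Comparing $E_0$ with $E$ gives
\[
 \vartheta\gtrsim\bigl((D_1/D_d)^{d^2}\vartheta^d\bigr)^\eta,
 \qquad\text{and hence}\qquad\vartheta\gtrsim(D_1/D_d)^\varepsilon.
\]
If $Y$ is reduced of pure dimension $j$, then $H_Y(D)\le\binom{D+j}{j}\deg Y$ for integers $D\ge1$, by~\cite{Chardin}. Comparing $E_0$ with $E_0\cap Y$ therefore gives
\begin{equation}\label{eq:stable}
 |E_0\cap Y|\lesssim(\deg Y/\mu_j)^\eta|E_0|.
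\end{equation}

Suppose that $0\le i<d$ and that $F_1,\ldots,F_i$ have been constructed for a set $E_i\subseteq E_0$ with $|E_i|\gtrsim|E_0|$. We construct $F_{i+1}$ and $E_{i+1}$; the lemma will follow with $E'=E_d$. After shrinking $E_i$, a fixed $i\times i$ Jacobian minor $J$ is nonzero on $E_i$. The variety $W=\{F_1=\cdots=F_i=0,\ J\ne0\}$ is smooth of dimension $n=d-i$, and $\deg W\lesssim\mu_n$. The remaining variables $y_1,\ldots,y_n$ are \'etale coordinates on it. For $i=0$, take $W=\A^d$ and $J=1$.

\emph{A polynomial that is nonzero on most of $W$.} Let $D=CD_{i+1}$, where $C$ is a large constant. Let $W_0$ be the union of the components of $W$ on which every polynomial of degree at most $D$ in the ideal of $E_0$ vanishes. Then
\[
 H_{W_0}(D)\le H_{E_0}(D)\le\mu_{n-1}D^{n-1}=\mu_nD^n/C .
\]
On the other hand, adjoin to $F_1,\ldots,F_i$ another $n$ polynomials, each a product of $\lfloor D/(2n)\rfloor$ general affine forms. The resulting system $\mathbf F$ has $\gtrsim D^n\deg W_0$ simple zeros on $W_0$. For such a zero $a$, write $\mathbf F(x)=M_a(x)(x-a)$. The polynomial $\det M_a$ has degree at most $D$, is nonzero at $a$, and vanishes at every other zero. Thus $H_{W_0}(D)\gtrsim D^n\deg W_0$, and so $\deg W_0\lesssim\mu_n/C$.

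By~\eqref{eq:stable}, we can fix $C$ so that $W_0$ contains at most half of $E_i$. A random $P\in\F_q[x]$ of degree at most $D$ that vanishes on $E_0$ is nonzero on any given remaining component with probability at least $1/2$. Fix a $P$ that is nonzero on components containing a quarter of $E_i$, and discard the other components and their points.

\emph{Bounding the order of vanishing.} The Hasse derivative $\partial_y^{(\alpha)}P$ on $W$ equals $P_\alpha/J^{2|\alpha|}$, where $P_\alpha$ is a polynomial of degree $O((1+|\alpha|)D)$. This follows by solving the equations $F(x'+Ju,y+J^2t)=0$ recursively for $u$ as a power series in $t$, where $x'$ denotes the variables of the minor $J$.

Let $M$ be a large integer, and let $Y_s\subset W$ be the locus where $P$ has order at least $sM$. At a point of $Y_{n+1}$, two consecutive members of the chain $Y_1\supseteq\cdots\supseteq Y_{n+1}$ have the same local dimension. The point therefore lies on a component $Y$ of some $Y_s$, with $s\le n$, that is contained in $Y_{s+1}$. The polynomials $P_\alpha$ with $|\alpha|<sM$ define $Y_s$ and have order at least $M$ along $Y$. For each $j<n$, apply B\'ezout's inequality~\cite[\S12.3]{Fulton} on $W$ to $P$ and $n-j-1$ general linear combinations of them. The components $Y$ of dimension $j$ have total degree
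\[
 \lesssim M^{-(n-j)}\mu_nD(MD)^{n-j-1}\lesssim\mu_j/M .
\]
By~\eqref{eq:stable}, we can fix $M$ so that $P$ has order less than $M'=(n+1)M$ at half of the remaining points.

\emph{Reducing the order to one.} Let $a$ be such a point, and let $\mathfrak p$ be the characteristic. Suppose first that some iterated derivative $\partial_y^\gamma P$ is nonzero at $a$, and take $|\gamma|$ minimal. Then $|\gamma|\le nM'$, since either $\mathfrak p>M'$ and $|\gamma|$ is the order of $P$, or every $\gamma_j<\mathfrak p\le M'$. Applying $|\gamma|-1$ of the operators $J\partial_{y_j}$ to $P$ gives a polynomial of order exactly one at $a$.

Otherwise $\mathfrak p\le M'$. Write locally $P=\sum g_\gamma^{\mathfrak p}(y-y(a))^\gamma$ on $W$, with all $\gamma_j<\mathfrak p$. Then every $g_\gamma$ vanishes at $a$. Write also
\[
 P\,(F_1\cdots F_i)^{\mathfrak p-1}=\sum_{0\le\beta_j<\mathfrak p}Q_\beta^{\mathfrak p}x^\beta,
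 \qquad Q_\beta\in\F_q[x].
\]
The ideal generated by the $Q_\beta$ does not depend on the choice of a basis over the ring of $\mathfrak p$th powers. Using monomials in the local coordinates $F_1,\ldots,F_i,y-y(a)$, we see that its restriction to $W$ is generated by the $g_\gamma$. Hence some $Q_\beta$ has positive order at $a$, smaller than that of $P$. Replace $P$ by it and repeat.

This procedure draws on a bounded list of polynomials of degree $O(D)$ that does not depend on $a$. One of them has order one on $W$ at a positive proportion of the points. This gives $F_{i+1}$ and $E_{i+1}$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The Plancherel inequality}

\begin{proof}[Proof of Theorem~\ref{thm:plancherel}]
Assume that $E$ and $\Sigma$ are nonempty, and put $c=d-k$ and $\Delta=\prod\deg F_i$. The zero set of the $F_i$ may be very singular away from $E$, so we move it in a family over a curve. The singularities then affect the estimate only through one matrix $\kappa$. Its contribution to the $N$th fiber power of the family grows polynomially in $N$, and it disappears when we take $N$th roots.

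\emph{Step 1: an incidence variety.} Take two copies of $\PP^{d+1}$, with coordinates $\bx=[x_0:x:z]$ and $\bxi=[\zeta:\xi:\xi_0]$ and hyperplane classes $h$ and $h'$. Put $\bx\cdot\bxi=x_0\zeta+x\cdot\xi+z\xi_0$, and let
\[
 \mathcal P=\{[1:x:z]:x\in E,\ z\in\F_q\},\qquad
 \mathcal H=\{[\zeta:\xi:1]:\zeta\in\F_q,\ \xi\in\Sigma\}.
\]
Let $I$ be the $\mathcal P\times\mathcal H$ incidence matrix of the relation $a\cdot b=0$. The additive group $\mathbb G_a$ acts by $z\mapsto z-tx_0$ and $\zeta\mapsto\zeta+t\xi_0$. Let $\Gamma$ be its subgroup $\F_q$. Call an element of a $\Gamma$-module \emph{balanced} if the sum of its translates is zero. The matrix $I$ sends the function $\chi(-\zeta)\varphi(\xi)$ to $\chi(z)\sum_\xi\varphi(\xi)\chi(x\cdot\xi)$. It therefore suffices to prove
\begin{equation}\label{eq:target}
 (g^{\mathsf T}If)^2\le q^k\Delta\deg S\,|g|^2|f|^2
\end{equation}
for balanced $g\in\Q^{\mathcal P}$ and $f\in\Q^{\mathcal H}$, where $|\cdot|$ is the Euclidean norm.

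Let $\overline S\subset\PP^d$ be the closure of $S$, and let $\widehat S\subset\PP^{d+1}$ be the cone over it, with free coordinate $\zeta$. Write $\bx^{(q)}$ for the coordinatewise $q$th power, and set
\[
 \mathcal A=\{(\bx,\bxi)\in\PP^{d+1}\times\widehat S:\ \bx\cdot\bxi=\bx^{(q)}\cdot\bxi=0\}.
\]
The fiber over $\bxi$ is a linear space of dimension $d-1$, or of dimension $d$ if $\bxi$ is $\F_q$-rational. Every component has dimension at least $d+k$, so $\mathcal A$ is irreducible of that dimension. The group $\Gamma$ acts on it.

We claim that every balanced class in $IH^*(\mathcal A)$ vanishes outside $\{\bxi\in\mathcal H\}$. The substitution $\mathbf y=\bx^{(q)}$ is a universal homeomorphism from $\mathcal A$ onto $\{\mathbf y\cdot\bxi=\mathbf y\cdot\bxi^{(q)}=0\}$. This variety is the birational image of a projective bundle over the blow-up $S'$ of $\widehat S$ at all its $\F_q$-points. By the decomposition theorem, with a splitting averaged over $\Gamma$, it suffices to prove the claim for $S'$. First blow up the $\F_q$-points with $\xi_0=0$. They are fixed by the connected group $\mathbb G_a$, so $\Gamma$ acts trivially on the intersection cohomology of the result. It remains to blow up the points of $\mathcal H$. These are smooth points, so the new classes are supported on the exceptional divisors. This proves the claim.

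\emph{Step 2: a family over a curve.} Let $\mathbb B$ be the product of the projective spaces of forms in $\bx$ of degrees $\deg F_1,\ldots,\deg F_c$. A point $t\in\mathbb B$ defines $Z_t\subset\PP^{d+1}$ and $V_t=\mathcal A\cap\{\bx\in Z_t\}$. The homogenized $F_i$ give a point $[F]\in\mathbb B$ fixed by $\mathbb G_a$. Since $\mathcal A\to\PP^{d+1}$ is surjective, the general $V=V_t$ is irreducible of dimension $2k$, by Bertini's theorem~\cite[6.3]{Jouanolou}.

For $b\in\mathcal H$, let $B_b\subset V$ be the fiber over $\bxi=b$. It is $Z_t\cap b^\perp$, which is smooth and irreducible of dimension $k$ and degree $\Delta$. The points $\bx$ for which $\bx^{(q)}$ annihilates the embedded tangent space of $\widehat S$ at $b$ form a $\PP^{c-1}$, and a general $Z_t$ avoids it. Hence $V$ is smooth along $B_b$, and the normal bundle of $B_b$ is the kernel of a surjection $\mathcal O^{k+1}\to\mathcal O(qh)$. Therefore
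\begin{equation}\label{eq:Bnorm}
 (-1)^kB_b\cdot B_b=q^k\Delta,\qquad B_b\cdot B_{b'}=0\quad(b\ne b').
\end{equation}

The universal family over $\mathbb B$ is an iterated projective bundle over $\mathcal A$. By~\ref{D2}, all invariant classes in $IH^*(V)$ come from $IH^*(\mathcal A)$. By Step~1, the balanced ones are supported on $\bigcup B_b$. By cohomological purity, they vanish in degrees below $2k$ and are combinations of the $[B_b]$ in degree $2k$. By hard Lefschetz, they also vanish in degrees above $2k$.

We now choose a smooth projective curve $T$ with a $\Gamma$-action and an equivariant map to $\mathbb B$, such that some $t_0\in T$ maps to $[F]$ and the monodromy group over $T$ is the full one. The monodromy group is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Thus fullness is detected by one connected finite \'etale cover $\mathbb B'$ of a $\Gamma$-stable open subset of $\mathbb B$. By Bertini's theorem, a general complete intersection curve of high degree in $\mathbb B/\Gamma$ through the image of $[F]$ has irreducible preimage in $\mathbb B'$. Let $T$ be the normalization of its preimage in $\mathbb B$. Let $\mathcal X\to T$ be the dominant component of the induced family, and let $\tau$ be the class of a fiber.

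\emph{Step 3: the cycles attached to $\mathcal P$.} For $a\in\mathcal P$, consider the locus $A_a=\{t=t_0,\ \bx=a\}$ in the family. It is $\widehat S\cap a^\perp\cong\overline S$. Near $A_a$, the equation $\bx^{(q)}\cdot\bxi=0$ determines $\zeta$, and the other equation becomes
\[
 (x-x^{(q)})\cdot\xi+(z-z^q)\xi_0=0 .
\]
Its differential in $\bx$ is $\xi\cdot dx+\xi_0\,dz$. By the transversality hypothesis, $Z_{t_0}$ is smooth of dimension $k+1$ at $a$, and this differential is nonzero on its tangent space for every $[\xi:\xi_0]\in\overline S$. Thus, near $A_a$, the family is smooth over $T\times\overline S$ and coincides with $\mathcal X$. The normal bundle of $A_a$ in the fiber $\mathcal X_{t_0}$ is the kernel of a surjection $\mathcal O^{k+1}\to\mathcal O(h')$.

By the excess intersection formula, the class $h'[A_a]\in H^*(\mathcal X_{t_0})$ is the pullback of the class of the point $a$ on $Z_{t_0}$. The latter is unchanged by $\Gamma$, because $\mathbb G_a$ acts on $Z_{t_0}$. Since $g$ is balanced,
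\begin{equation}\label{eq:Aprimitive}
 h'\sum_ag(a)[A_a]=0\qquad\text{in }H^*(\mathcal X_{t_0}).
\end{equation}

\emph{Step 4: the classes attached to $\mathcal H$.} The subscheme $\{\bxi=b\}$ of $\mathcal X$ is regularly embedded of codimension $k$ over a dense open subset of $T$ and near every $A_a$. Resolve its structure sheaf by vector bundles. The $k$th syzygy is locally free on the open set just described. Blow up the product of the Fitting ideals of these syzygies and of their $\Gamma$-translates. We obtain an equivariant modification $X\to\mathcal X$ on which the syzygies are locally free modulo torsion. Its exceptional divisor $\E_0$ misses the general fiber and every $A_a$.

Taking Chern characters, we extend the cycles $B_b$ to classes $B_b\in A^k(X)$ with
\begin{equation}\label{eq:AB}
 \int_{A_a}B_b=I(a,b).
\end{equation}
Indeed, if $a\cdot b=0$, then near $A_a$ the subscheme $\{\bxi=b\}$ is the fiber over a smooth point of $\overline S$. Otherwise it misses $A_a$.

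Write $B_f=\sum f(b)B_b$. For small rational $\varepsilon>0$, the class
\[
 L=qh+\tau+\varepsilon h'-\varepsilon^2\E_0
\]
is ample and $\Gamma$-invariant. Step~2 and~\ref{D2} show that, for balanced $f$,
\[
 L\tau B_f=0,\qquad\tau L^{-1}(\tau B_f)=\tau B_{\mathsf Mf},
\]
where $\mathsf M$ is a linear operator on the space of balanced functions. By~\eqref{eq:Bnorm},
\[
 G_L(\tau B_f,\tau B_{f'})=q^k\Delta\,f'^{\mathsf T}\mathsf Mf,\qquad
 G_L(\tau B_f,LB_{f'})=q^k\Delta\,f'^{\mathsf T}f .
\]
The first identity shows that $\mathsf M$ has entries in $R$. The second, together with~\eqref{eq:CS} extended to real $f$ by continuity, shows that $\rho\mathsf M$ is positive definite. Hence $\kappa=\mathsf M^{-1}$ exists and has entries in $R$. The class $\widehat B_f=L^{-1}(\tau B_{\kappa f})\in IH^{2k}(X)$ satisfies
\begin{equation}\label{eq:canonical}
 \tau\widehat B_f=\tau B_f,\qquad L\widehat B_f=\tau B_{\kappa f}.
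\end{equation}

Each entry of $\kappa$ is a rational function $\psi(\varepsilon)$ over $\overline\Q_\ell$. A linear dependence among the functions $\varepsilon^i$ and $\varepsilon^i\psi(\varepsilon)$, for $i$ in a finite range, is expressed by the vanishing of determinants of their values. It therefore persists under $\rho$. Thus $\rho\psi(\varepsilon)$ agrees with a real rational function for all but finitely many $\varepsilon$. In particular, there is a constant $C$, depending on all the data but not on $\varepsilon$, such that
\begin{equation}\label{eq:kappa}
 \norm{\rho\kappa}\le\varepsilon^{-C}\qquad\text{for all small }\varepsilon .
\end{equation}

\emph{Step 5: an upper bound on the fiber power.} Let $N$ be large, and put $\varepsilon=1/(4N)$ and $n=kN$. Let $X_N$ be the dominant component of the $N$th fiber power of $X$ over $T$. It has dimension $2n+1$. A subscript $i$ will denote pullback from the $i$th factor. The divisor $\mathbf L=\sum L_i$ is ample.

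For $\ba\in\mathcal P^N$, let $A_\ba=\prod A_{a_i}\cong\overline S{}^N$. These subvarieties are disjoint, and $X_N$ is smooth over $T\times\overline S{}^N$ near them. For a function $u$ on $\mathcal P^N$, write $A_u=\sum u(\ba)[A_\ba]$. Put $\bg=g^{\otimes N}$. On $A_\ba$ we have $\mathbf L=\varepsilon\sum h_i'$, so~\eqref{eq:Aprimitive} gives $\mathbf LA_\bg=0$. We claim that
\begin{equation}\label{eq:upper}
 \rho G_{\mathbf L}(A_\bg,A_\bg)\le4(\deg S)^N|g|^{2N}.
\end{equation}

Blow up all the $A_\ba$, with total exceptional divisor $\E$. The ideal of their union is locally generated by a parameter of $T$ at $t_0$ and by the functions $x_j^q-x_j$ and $z^q-z$ on the factors. Hence a curve not contained in $\E$ has $\E$-degree at most its degree for $\tau+q\sum h_i$. A curve contained in $\E$ has nonpositive $\E$-degree, since the conormal bundles are globally generated. Thus $\tau+q\sum h_i-\E$ is nef, and $\widetilde{\mathbf L}=\mathbf L-w\E$ is ample for rational $0<w\le1/2$.

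The conormal bundle of $A_\ba$ has total Chern class $\prod(1-h_i')^{-1}$. The number $\lambda$ in Lemma~\ref{lem:blowup} is therefore independent of $\ba$, and
\[
 (\deg S)^N\le\lambda\le(\deg S)^N\sum_{j=0}^n(N\varepsilon/w)^j .
\]
The ratio $\vartheta=w/\lambda$ is continuous in $w$ and tends to zero with $w$. At $w=1/2$ it is at least $\vartheta_0=\frac14(\deg S)^{-N}$.

Let $\mathsf G$ be the symmetric matrix with entries $G_{\mathbf L}([A_\ba],[A_{\ba'}])$. Let $y_\ba$ be the classes from Lemma~\ref{lem:blowup}, and put $y_u=\sum u(\ba)y_\ba$. The two identities of that lemma give
\[
 \widetilde{\mathbf L}\bigl(\mathbf L^{-1}A_u-\vartheta y_{\mathsf Gu}\bigr)=A_{(1-\vartheta\mathsf G)u}.
\]
The class $A_\bg$ has degree $2n+2$, so it vanishes on each $A_\ba$. It is therefore killed by $\E$ and orthogonal to each $y_\ba$. Whenever $1-\vartheta\rho\mathsf G$ is invertible, \eqref{eq:CS} on the blow-up gives
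\[
 0\le\rho G_{\widetilde{\mathbf L}}(A_\bg,A_\bg)
 =\bg^{\mathsf T}\rho\mathsf G\,(1-\vartheta\rho\mathsf G)^{-1}\bg
 =\sum_\mu\frac{\mu\,|\bg_\mu|^2}{1-\vartheta\mu},
\]
where $\bg_\mu$ is the component of $\bg$ in the $\mu$-eigenspace of $\rho\mathsf G$. If $\bg_\mu\ne0$ for some $\mu>1/\vartheta_0$, the right side would be negative for $\vartheta$ slightly larger than $1/\mu$. This proves~\eqref{eq:upper}.

\emph{Step 6: conclusion.} Choose a smooth alteration of $X_N$ whose projections to $X$ factor through a smooth alteration of $X$. On it put $y=\prod_i(\widehat B_f)_i$, using~\ref{D1}. By~\eqref{eq:canonical},
\[
 \tau y=\tau\prod_i(B_f)_i,\qquad
 \mathbf Ly=\omega:=\tau\sum_i(B_{\kappa f})_i\prod_{j\ne i}(B_f)_j .
\]
The class $\omega$ lies in the $R$-span of $A^{n+1}(X_N)$, and $\mathbf L\omega=0$ by Step~4. By~\eqref{eq:Bnorm},
\[
 G_{\mathbf L}(\omega,\omega)=N(q^k\Delta)^N|f|^{2N-2}f^{\mathsf T}\kappa f .
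\]

Next, $[A_\ba]$ is divisible by $\tau$ in $IH^*(X_N)$. By duality, it suffices to show that a class $\alpha$ with $\tau\alpha=0$ restricts to zero on $A_\ba$. By~\ref{D2}, such a class vanishes on the geometric generic fiber, and hence in the cohomology of the nearby cycles at $t_0$. Along $A_\ba$, the nearby cycles agree with the restriction of the intersection complex, because $X_N$ is smooth over $T\times\overline S{}^N$ there. This proves the divisibility.

We may therefore replace $y$ by $\prod(B_f)_i$ when pairing with $A_\bg$. By~\eqref{eq:AB},
\[
 G_{\mathbf L}(\omega,A_\bg)=(-1)^n(g^{\mathsf T}If)^N .
\]
Since $\mathbf LA_\bg=0$, we have $\nu_1(A_\bg)=G_{\mathbf L}(A_\bg,A_\bg)$. Combining~\eqref{eq:CS}, \eqref{eq:kappa} and~\eqref{eq:upper}, we obtain
\[
 (g^{\mathsf T}If)^{2N}\le(4N)^{C+1}\bigl(q^k\Delta\deg S\,|g|^2|f|^2\bigr)^N .
\]
Taking $N$th roots and letting $N\to\infty$ proves~\eqref{eq:target}.
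\end{proof}

We next remove the assumptions on $S$, at the cost of a constant.

\begin{proposition}\label{prop:singular}
Let $S\subset\A^d$ have dimension $m<d$ and complexity at most $\delta$. If $F_1,\ldots,F_{d-m}$ are transverse to $S$ along $E$, then
\[
 \K(E,S(\F_q))\lesssim_{d,\delta}q^m\prod_i\deg F_i .
\]
\end{proposition}
\begin{proof}
We may assume that $q$ is large. Stratify $S$ by iterated singular loci. This covers $S(\F_q)$ by boundedly many sets $\{\xi\in S_1(\F_q):J(\xi)\ne0\}$. Here $S_1\subseteq S$ has bounded complexity and pure dimension $k\le m$, the polynomial $J\in\F_q[\xi]$ has bounded degree, and $S_1$ is nonsingular where $J\ne0$. Divide $\F_q^*$ into boundedly many blocks $\mathcal B$ such that $Q=\prod_{t\in\mathcal B}(J-t)$ has degree less than $q$. It suffices to treat $\Sigma=\{\xi\in S_1(\F_q):Q(\xi)=0\}$.

Adjoin to the $F_i$ another $m-k$ general linear combinations of the polynomials $x_j^q-x_j$. Their gradients are general vectors, so the enlarged system is transverse to $S_1$ along $E$. The product of its degrees is $\Delta=q^{m-k}\prod\deg F_i$. If $k=0$, then $|E|\le\Delta$ by B\'ezout's inequality, and the result follows. Otherwise consider
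\[
 S_2=\{(\xi,t)\in S_1\times\A^1:t^q-t=Q(\xi)\}.
\]
It is \'etale over $S_1$, and $S_2(\F_q)=\Sigma\times\F_q$ consists of nonsingular points. Since $\deg Q<q$, we have $(S_2)_\infty\subseteq(S_1)_\infty\times\{0\}$ and $\deg S_2\le q\deg S_1$. Apply Theorem~\ref{thm:plancherel} to each component of $S_2$ and the set $E\times\{0\}$, with the last coordinate as an additional equation. Summing gives
\[
 q\,\K(E,\Sigma)=\K(E\times\{0\},\Sigma\times\F_q)\le q^{k+1}\Delta\deg S_1 .\qedhere
\]
\end{proof}

\subsection{The endpoint estimate}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $c=d-m$ and $\beta=1-2/r$. Let $e(u)$ be the minimum of $u-\dim(S_\infty\cap U)$ over rational subspaces $U$ of dimension $u$. A linear hyperplane lowers the dimension of a cone by at most one, so $e$ is nondecreasing. Also $e(0)=0$ and $e(d)=c$. Under the hypothesis of (i), there is an $\varepsilon\in(0,1)$, depending only on $d$ and $r$, such that
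\begin{equation}\label{eq:slack}
 c\le\beta d,\qquad c-e(u)\le\beta(d-u)-\varepsilon\quad(0<u<d).
\end{equation}

Apply Lemma~\ref{lem:polynomials} to a nonempty set $E$, with this $\varepsilon$. For $1\le j\le c$, let $u_j$ be the least $u$ with $e(u)\ge j$. Let $P_j$ be a general $\Fb$-linear combination of $F_1,\ldots,F_{u_j}$.

We claim that $P_1,\ldots,P_c$ are transverse to $S$ along $E'$. Fix $x\in E'$ and $j$. The gradients of $F_1,\ldots,F_{u_j}$ at $x$ span a rational subspace of dimension $u_j$, in which $S_\infty$ has codimension at least $j$. For fixed $t_1,\ldots,t_{j-1}$, the condition
\[
 \nabla P_j(x)+\sum_{i<j}t_i\nabla P_i(x)\in S_\infty
\]
thus has codimension at least $j$ in the space of coefficients. There are only $j-1$ parameters $t_i$, so general coefficients avoid it for every choice of the $t_i$. Since $0\in S_\infty$, this also proves that the gradients are independent.

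By~\eqref{eq:slack},
\[
 \prod_{j=1}^c\deg P_j\lesssim D_1^c\prod_{u=1}^{d-1}\Bigl(\frac{D_{u+1}}{D_u}\Bigr)^{c-e(u)}
 \le(D_1\cdots D_d)^\beta\Bigl(\frac{D_1}{D_d}\Bigr)^\varepsilon
 \lesssim\vartheta|E|^\beta,
\]
where $\vartheta=|E'|/|E|$. Proposition~\ref{prop:singular} gives $\K(E',S(\F_q))\le C_0q^m\vartheta|E|^\beta$.

We now prove~\eqref{eq:local}, with constant $C=C_0/\beta$, by induction on $|E|$. The induction hypothesis for $E\setminus E'$ and the inequality $(1-\vartheta)^\beta\le1-\beta\vartheta$ give
\[
 \K(E,S(\F_q))\le\bigl(C_0\vartheta+C(1-\vartheta)^\beta\bigr)q^m|E|^\beta\le Cq^m|E|^\beta .
\]
This proves (i).

Suppose that $|S(\F_q)|\gtrsim q^m$. Then~\eqref{eq:local} reads
\[
 \norm{(f\,d\sigma)^\vee}_{L^2(E,dc)}\lesssim|E|^{1/2-1/r}\norm f_{L^2(S,d\sigma)}.
\]
Applied to the superlevel sets of $|(f\,d\sigma)^\vee|$, this is the weak-type $(2,r)$ estimate. If~\eqref{eq:sections} is only assumed to hold weakly and $s>r$, it holds strictly with any exponent $r_1\in(r,s)$ in place of $r$. Interpolating the weak-type $(2,r_1)$ estimate with $R_S^*(2\to\infty)=1$ proves (ii).
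\end{proof}

\subsection{The varieties $S_{m,d}$ and sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta_1,\ldots,\theta_d$ be the conjugates of $\theta$. The embeddings of $\F_{q^d}$ give linear coordinates $\xi_1,\ldots,\xi_d$ over $\Fb$, which Frobenius permutes cyclically. In these coordinates $S$ is parametrized by $\xi_i=1/P(\theta_i)$, where $P$ is monic of degree $m$. For any set $\mathcal J$ of $m+1$ indices, Lagrange interpolation gives a relation $\sum_{i\in\mathcal J}c_iP(\theta_i)=1$. Hence
\[
 \prod_{j\in\mathcal J}\xi_j=\sum_{i\in\mathcal J}c_i\prod_{j\in\mathcal J\setminus\{i\}}\xi_j\qquad\text{on }S.
\]
It follows that every point of $S_\infty$ has at most $m$ nonzero coordinates.

Let $U$ be rational of dimension $u$, and let $\mathcal I$ be a set of $d-m$ indices. Since $U$ is rational, the rank on $U$ of the coordinates in $\mathcal I$ does not change when $\mathcal I$ is shifted cyclically. Choose $u$ coordinates that are independent on $U$. By averaging, some shift of $\mathcal I$ contains at least $(d-m)u/d$ of them. Thus the subspace of $U$ on which the coordinates in $\mathcal I$ vanish has dimension at most $mu/d$. Consequently
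\[
 \dim(S_\infty\cap U)\le\frac md\dim U .
\]
This is~\eqref{eq:sections} with $r=2d/m$. If $\gcd(m,d)=1$ and $0<u<d$, then $mu/d$ is not an integer, so the inequality is strict. Theorem~\ref{thm:general} now gives the $L^2$ estimates. The estimates for $p>2$ follow from H\"older's inequality, and those for $p<2$ by interpolation with $R_S^*(1\to\infty)=1$.

For sharpness we recall the two tests of~\cite{MT}. If $f$ is the indicator of one point, its extension has constant modulus, and $R_S^*(p\to r)\gtrsim q^{d/r-m/p'}$. If $f=1$, Plancherel and H\"older give $R_S^*(p\to r)\gtrsim q^{d/r-m/2}$ for $r\ge2$, and $R_S^*(p\to r)$ only increases as $r$ decreases. Hence both conditions in~\eqref{eq:necessary} are necessary.
\end{proof}

\section{An application to signal recovery}\label{sec:recovery}

Suppose that the Fourier coefficients of a signal $g:\F_q^d\to\mathbb C$ are lost on a set $\Sigma$. The criterion of Donoho and Stark~\cite{DS} recovers $g$ when $|\operatorname{supp}g|<q^d/(2|\Sigma|)$. Iosevich and Mayeli~\cite{IM} showed that restriction estimates and Bourgain's random $\Lambda(r)$ sets allow much larger supports. Pham and Xue~\cite{PXodd} treated subsets of spheres in odd dimensions. There, affine subspaces of the sphere prevent recovery beyond supports of order $q^{(d+3)/2}$. Theorem~\ref{thm:main} gives explicit sets with the recovery property of the random ones.

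\begin{theorem}\label{thm:recovery}
Let $1\le m<d$ be coprime, and let $\Sigma\subseteq S_{m,d}(\F_q)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $2<s<2d/m$, the set $\Sigma$ is a $\Lambda(s)$ set with constant $O_{d,s}(1)$. That is, $\norm v_s\lesssim_{d,s}\norm v_2$ whenever $v$ has Fourier support in $\Sigma$, where the norms are taken with respect to the uniform probability measure on $\F_q^d$.
\item There is an $\varepsilon_d>0$ with the following property. If $g$ has at most $\varepsilon_dq^d$ nonzero entries, then $g$ is the unique function of least $\ell^1$ norm with its Fourier coefficients outside $\Sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $r=2d/m$, and let $v$ have Fourier support in $\Sigma$. By~\eqref{eq:local} and Plancherel,
\[
 \sum_{x\in E}|v(x)|^2\lesssim_d\Bigl(\frac{|E|}{q^d}\Bigr)^{1-2/r}\sum_{x\in\F_q^d}|v(x)|^2 .
\]
Applying this to the superlevel sets of $|v|$, we find that $|v|>t\norm v_2$ on a proportion $O_d(t^{-r})$ of the space. Integration in $t$ proves (i).

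By (i) and H\"older's inequality, $\norm v_2\lesssim_d\norm v_1$. Let $E=\operatorname{supp}g$. If $v\ne0$ and $\varepsilon_d$ is small, Cauchy--Schwarz gives
\[
 \sum_{x\in E}|v(x)|\le C_d\,\varepsilon_d^{1/2}\sum_x|v(x)|<\frac12\sum_x|v(x)|.
\]
Hence $\sum|g+v|\ge\sum|g|-\sum_{x\in E}|v|+\sum_{x\notin E}|v|>\sum|g|$, which proves (ii).
\end{proof}

Thus, for every rational $r>2$, we have explicit sets of size comparable to $n^{2/r}$, in groups of order $n$, that are uniformly $\Lambda(s)$ for each $s<r$. The support size in (ii) is optimal up to the constant $\varepsilon_d$. For $m=d-1$ it is of order $q^d$, whereas the classical criterion allows only order $q$.

\end{document}
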